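\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{{\textup d}}
\newcommand{\lag}{\langle}
\newcommand{\rag}{\rangle}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\UU}{{\mathcal U}}
\newcommand{\VV}{{\mathcal V}}
\newcommand{\WW}{{\mathcal W}}
\newcommand{\MM}{{\mathfrak M}}
\newcommand{\NN}{{\mathfrak N}}
\newcommand{\CC}{{\mathfrak C}}
\newcommand{\PP}{{\mathfrak P}}
\newcommand{\aA}{{\mathfrak A}}
\newcommand{\GG}{{\mathfrak G}}
\newcommand{\zz}{{\mathfrak z}}
\newcommand{\rr}{{\mathfrak r}}
\newcommand{\DD}{{\mathfrak d}}
\newcommand{\vac}{\Omega_{\rm R}}
\newcommand{\LR}{L_{\rm R}}
\newcommand{\MR}{\MM_{\rm R}}
\newcommand{\JR}{J_{\rm R}}
\newcommand{\HS}{H_{\rm S}}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}

\theoremstyle{plain}
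\newtheorem*{mta}{Theorem A}
\newtheorem*{mtb}{Theorem B}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Asymptotic completeness at positive temperature for spin--boson and Pauli--Fierz systems with arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a quantum system with finitely many levels coupled linearly to a massless Bose field at positive temperature. We prove that the thermal wave operators are unitary, so that the interacting $W^*$-dynamical system is isomorphic to the free field alone. The result holds at every temperature and every non-zero coupling, under a regularity condition and a non-vanishing condition on the form factors and two generic algebraic conditions on the small system. It covers the Ohmic spin--boson model and answers, for this class, a question of M\o ller. The proof reduces completeness to a control problem: a classical force with finitely many components has to synchronise two copies of the system that see the same incoming radiation.
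\end{abstract}

\tableofcontents

\setcounter{section}{-1}

\section{Introduction}\label{S:0}

This paper deals with the scattering theory of a small quantum system immersed in thermal radiation. No parameter is assumed to be small. The general model is described in Section~\ref{S:1}. Here we restrict ourselves to the spin--boson Hamiltonian
\begin{equation}\label{0.1}
\HS\otimes 1+1\otimes \dd\Gamma(|k|)+\lambda\, Q\otimes\varphi(g)
\end{equation}
on $\C^2\otimes\Gamma(L^2(\R^3))$, where $\HS$ and $Q$ are Hermitian matrices, $\lambda\in\R$, and
\begin{equation}\label{0.2}
g(k)=|k|^{a}\chi(|k|),\qquad a=-\tfrac12\quad\text{or}\quad a\ge\tfrac12,
\end{equation}
with an even, strictly positive Schwartz function $\chi$. The value $a=-1/2$ is the Ohmic case.

At inverse temperature $\beta\in(0,\infty)$, the free field is described by the Araki--Woods factor $\MR$, its dynamics $\sigma_t=\mathop{\rm Ad}e^{it\LR}$, and a vector $\vac$. The coupled system is described by the algebra $\MM=B(\C^2)\otimes\MR$, a dynamics $\tau_t=\mathop{\rm Ad}e^{itL}$, and a KMS vector $\Omega$. For a total set of Weyl operators $W\in\MR$, the asymptotic fields
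$$
W^\pm=\lim_{t\to\pm\infty}\tau_t(\sigma_{-t}(W))
$$
exist, and the formula $\WW_\pm W\vac=W^\pm\Omega$ defines two isometries, the wave operators. The system is \emph{asymptotically complete} if they are onto. This means that every observable, including the spin, is a function of the incoming radiation alone, and also of the outgoing radiation alone. Our main result for this model reads as follows.

\begin{mta}
Let $[\HS,Q]\ne0$, and let $g$ be given by~\eqref{0.2}. Then, for all $\lambda\neq0$ and $\beta\in(0,\infty)$, the operators $\WW_\pm$ are unitary, and
$$
\WW_\pm^*\,\MM\,\WW_\pm=\MR,\qquad \WW_\pm^*L\WW_\pm=\LR,\qquad \WW_\pm\vac=\Omega .
$$
\end{mta}

The condition $[\HS,Q]\ne0$ is necessary. Theorem~\ref{T:1.3} below treats any finite number of levels and of coupling operators.

Whether such unitary wave operators exist for Pauli--Fierz systems is one of the open problems listed by M\o ller in~\cite{Mol14}. To our knowledge, the answer was not known for~\eqref{0.1} even for small $\lambda$. The published results concern the weaker property of return to equilibrium, that is, mixing. It was proved at weak coupling in~\cite{JP96,BFS00,DJ03,FM04,DK11}, and for arbitrary coupling but small tunnelling in~\cite{KMS15}; see~\cite{DJP26} for a recent account. Completeness at positive temperature goes back to Robinson~\cite{Rob73}. It is known for small perturbations of quasi-free systems~\cite{BM83,Maa84}, where the Dyson series converges uniformly in time. That method does not apply to~\eqref{0.1}, because the uncoupled system is not even ergodic. At zero temperature, completeness was proved in~\cite{DG99} for massive bosons and in~\cite{DGK15} for the massless spin--boson model at weak coupling. These proofs use a Hamiltonian that is bounded from below. The spectrum of $L$ is the whole line, so conservation of $L$ does not prevent a state from radiating forever.

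Theorem~A transfers every dynamical property of the free field to the coupled system. We single out three consequences.

\begin{mtb}
Under the hypotheses of Theorem~A, the following properties hold.
\begin{enumerate}
\item[\rm(i)] The scattering operator $\WW_+^*\WW_-$ is unitary.
\item[\rm(ii)] On $\Omega^\bot$, the operator $L$ has Lebesgue spectrum of infinite multiplicity on~$\R$.
\item[\rm(iii)] For all $A,B\in\MM$, we have $[\tau_t(A),B]\to0$ strongly as $|t|\to\infty$.
\end{enumerate}
\end{mtb}

Property (iii) says that all out-of-time-order commutators decay. Mixing gives only weak convergence.

The proof has three parts. First, we show that the system is mixing, also after a constant force is added to it. Second, we express the projection onto the range of $\WW_-$ through the correlations of two copies of the system, one in $\MM$ and one in the commutant, which are coupled to the field at two widely separated times in the past. These correlations are not affected, at late times, by a classical force $-\kappa(t)Q$, because such a force can be produced by an incoming coherent wave. Third, we construct a force that synchronises the two copies. It is first kept large and constant, which brings both copies and the nearby field close to one fixed pure state. It is then removed in small steps.

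Several ingredients have precedents. For Markov chains, the relation between completeness, synchronising inputs, and couplings of two copies is due to K\"ummerer and Maassen~\cite{KM00} and to Gohm, K\"ummerer, and Lang~\cite{GKL06}; see also~\cite{GHK17}. In that setting, mixing does not imply completeness. Jak\v si\'c and Pillet~\cite{JP98} used a non-vanishing form factor to prove mixing for classical open systems at any coupling, and Section~\ref{S:2.1} is a quantum counterpart of their result. The slow removal of the force is a discrete form of the isothermal theorem of~\cite{ASF05}. The reduction of an ergodic property to controllability by finitely many inputs is used for randomly forced PDEs in~\cite{KNS20,Ner21}.

Section~\ref{S:1} contains the general theorem and derives it from the results of the two following sections. Mixing and the two-copy formula are proved in Section~\ref{S:2}, and the synchronising control is constructed in Section~\ref{S:3}. Section~\ref{S:4} checks the hypotheses for~\eqref{0.1} and for other models.

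\subsubsection*{Notation}

Scalar products are antilinear in the first argument. We write $\Gamma(\zz)$ for the bosonic Fock space over $\zz$, and
$$
\varphi(F)=2^{-1/2}\big(a(F)+a^*(F)\big),\qquad W(F)=e^{i\varphi(F)}
$$
for the field and Weyl operators. Thus
\begin{equation}\label{0.3}
W(F)\varphi(G)W(F)^*=\varphi(G)-\Im\lag F,G\rag .
\end{equation}

\noindent
$\hat F(x)=(2\pi)^{-1/2}\int e^{-ixs}F(s)\,\dd s$ is the Fourier transform, and $H^\alpha$ is the Sobolev space of order $\alpha$.

\smallskip\noindent
$L^1_0$ is the space of functions $\kappa\in L^1(\R;\R^m)$ with zero integral.

\smallskip\noindent
A prime on an algebra denotes its commutant. Identity factors in tensor products are omitted. The letter $C$ stands for constants that may depend on the model, but not on the control.

\section{Asymptotic completeness}\label{S:1}

\subsection{Preliminaries}\label{S:1.1}

Let $K=\C^n$, and let $\HS,Q_1,\dots,Q_m$ be Hermitian matrices. For $v\in\R^m$, we put $v\cdot Q=\sum_kv_kQ_k$. The one-boson space is $L^2(\R_+;\GG)$, where $s\in\R_+$ is the energy and $\GG$ is a separable Hilbert space with a conjugation. The interaction is $\sum_kQ_k\otimes\varphi(g_k)$; the coupling constant is included in the form factors $g_k$.

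We use the Araki--Woods representation~\cite{AW63} in the form of~\cite{JP96,DJ03}. Let $\zz=L^2(\R;\GG)$ and $\FF=\Gamma(\zz)$, let $\vac$ be the vacuum, and let $\LR=\dd\Gamma(s)$ and $\sigma_t=\mathop{\rm Ad}e^{it\LR}$. For $F\in\zz$, put
$$
F_t(s)=e^{its}F(s),\qquad F^\sharp(s)=\overline{F(-s)},
$$
so that $\sigma_t(W(F))=W(F_t)$. Consider the closed real subspace
$$
\rr=\{F\in\zz:\ F^\sharp=e^{-\beta s/2}F\}.
$$
Its elements are determined by their restrictions to $\R_+$, which are arbitrary. The algebra $\MR=\{W(F):F\in\rr\}''$ is a factor. The vector $\vac$ is cyclic and separating for it, and the modular conjugation $\JR$ satisfies $\JR\varphi(F)\JR=\varphi(F^\sharp)$. The thermal form factors $G_k\in\rr$ are defined by
$$
G_k(s)=(1-e^{-\beta s})^{-1/2}g_k(s),\qquad s>0.
$$
Our hypotheses are the following.
\begin{description}
\item[(H$_1$)] We have $sG_k\in\zz$ and $G_k\in H^\alpha(\R;\GG)$ for some $\alpha>3/2$ and all $k$.
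\item[(H$_2$)] For every $s>0$, the vectors $G_1(s),\dots,G_m(s)$ are linearly independent over $\C$.
\item[(H$_3$)] Only scalar matrices commute with all of $\HS,Q_1,\dots,Q_m$.
\item[(H$_4$)] For some $\nu\in\R^m$, the largest eigenvalue of $\nu\cdot Q$ is simple.
\end{description}
They are in force throughout Sections~\ref{S:1}--\ref{S:3}.

The algebra $\MM=B(K)\otimes1\otimes\MR$ acts in standard form on $\HH=K\otimes\bar K\otimes\FF$. Its modular conjugation $J$ is the product of the antilinear flip and $\JR$. The unit vector $\Xi=n^{-1/2}\sum_ie_i\otimes\bar e_i\otimes\vac$, where $\{e_i\}$ is an orthonormal basis of $K$, is cyclic and separating and lies in the natural cone. For a control $\kappa\in L^1_{\rm loc}(\R;\R^m)$, let
\begin{equation}\label{1.1}
H^\kappa(t)=\HS-\kappa(t)\cdot Q+\sum_{k=1}^mQ_k\,\varphi(G_{k,t}),\qquad G_{k,t}=(G_k)_t .
\end{equation}
For a constant control $v\in\R^m$, the Liouvillean is
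$$
L_v=\LR+H^v(0)-JH^v(0)J .
$$
We use the following known facts.
\begin{description}
\item[(P$_1$)] If $G_k,sG_k\in\zz$, then $L_v$ is essentially self-adjoint on the intersection of the domains of its terms, and $\tau^v_t=\mathop{\rm Ad}e^{itL_v}$ preserves $\MM$. The natural cone contains a cyclic and separating unit vector $\Omega_v$ whose modular operator is $e^{-\beta L_v}$. No smallness of the coupling is required. See~\cite{DJ03,DJP03}.
\item[(P$_2$)] Up to normalisation, $\Omega_v=e^{-\beta(L_0-v\cdot Q)/2}\Omega_0$, and $v\mapsto\Omega_v$ is real analytic. This is Araki's perturbation theory; see~\cite{DJP03} or Section~5.4 in~\cite{BR}.
\item[(P$_3$)] Let $\NN\subset\MM$ be a von Neumann subalgebra invariant under the modular group of $\Omega_v$. Then there is a conditional expectation $E:\MM\to\NN$ such that $E(A)\Omega_v$ is the orthogonal projection of $A\Omega_v$ onto $\overline{\NN\Omega_v}$; see~\cite{Tak72}.
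\end{description}
In particular, $L_v\Omega_v=0$ and $J\Omega_v=\Omega_v$. Moreover, $\lag\Xi,\Omega_v\rag>0$, since orthogonal vectors of the natural cone have orthogonal supports. We put $\omega_v=\lag\Omega_v,\cdot\,\Omega_v\rag$. The indices $v$ and $\kappa$ are omitted when they are zero.

We work in the interaction picture of the field. Consider a Hamiltonian $\mathbf H(t)=h(t)+\sum_ih_i(t)\varphi(F_i(t))$, where the sum is finite, $h$ and $h_i$ are Hermitian matrices on $K\otimes\bar K$, $h$ is locally integrable, the $h_i$ are bounded and measurable, and the $F_i$ are continuous in $\zz$. Its Dyson series converges on finite-particle vectors. It defines the unique unitary propagator $\UU(t,r)$ of $i\dot\Psi=\mathbf H(t)\Psi$, which preserves the form domain of the number operator. By a \emph{solution} we mean any function $\Psi(t)=\UU(t,0)\Psi(0)$. If $\VV$ is the propagator of a second such Hamiltonian $\tilde{\mathbf H}$, and $Y$ is a matrix, then
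\begin{equation}\label{1.2}
\VV(0,\rho)Y\Psi(\rho)\Big|_{\rho=t_1}^{\rho=t_2}=i\int_{t_1}^{t_2}\VV(0,\rho)\big(\tilde{\mathbf H}(\rho)Y-Y\mathbf H(\rho)\big)\Psi(\rho)\,\dd\rho .
\end{equation}
By density, this holds for every solution when tested against finite-particle vectors. Hence it holds in $\HH$ whenever the field operators left in the integrand, applied to $\Psi(\rho)$, are defined and locally bounded in $\rho$.

Let $S^\kappa(t,r)$ be the propagator of~\eqref{1.1}. By~\eqref{0.3} and uniqueness, it commutes with $\MM'$, so it belongs to $\MM$. For the same reason,
\begin{equation}\label{1.3}
W(F)S(t,r)W(F)^*=S^{\kappa_F}(t,r),\qquad \kappa_F(t)=\big(\Im\lag F,G_{k,t}\rag\big)_{k=1}^m .
\end{equation}
Thus a coherent displacement of the field acts as a control. By~\eqref{1.2},
\begin{equation}\label{1.4}
\|S^\kappa(t,r)-S^{\kappa'}(t,r)\|\le C\|\kappa-\kappa'\|_{L^1}.
\end{equation}
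For constant controls and $A\in\MM$, we have
\begin{gather}
S^v(t,r)\,JS^v(t,r)J=e^{it\LR}e^{-i(t-r)L_v}e^{-ir\LR},\label{1.5}\\
S^v(t,r)^*\sigma_t(A)S^v(t,r)=\sigma_r\big(\tau^v_{t-r}(A)\big).\label{1.6}
\end{gather}

Let $\DD$ be the space of functions $F\in\rr\cap H^1(\R;\GG)$ with compact support in $\R\setminus\{0\}$. It is dense in $\rr$ and invariant under $F\mapsto F_t$, and $\hat F\in L^1$ for $F\in\DD$. The span $\aA$ of the operators $YW(F)$, with $Y\in B(K)$ and $F\in\DD$, is a strongly dense $*$-subalgebra of $\MM$. By the Weyl relations and the Riemann--Lebesgue lemma,
\begin{equation}\label{1.7}
\|[W(F_t),A]\|\to0\quad\text{as }|t|\to\infty,\qquad F\in\DD,\ A\in\aA .
\end{equation}

\begin{lemma}\label{L:1.1}
The set $\{\kappa_F:F\in\DD\}$ is a dense subspace of $L^1_0$.
\end{lemma}
\begin{proof}
Since $F,G_k\in\rr$, we have
$$
\Im\lag F,G_{k,t}\rag=\frac1{2i}\int_\R e^{its}(1-e^{-\beta s})\lag F(s),G_k(s)\rag_\GG\,\dd s .
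$$
So $\hat\kappa_F$ is an $H^1$ function with compact support in $\R\setminus\{0\}$, and $\kappa_F\in L^1_0$.

Let $\kappa$ be $\R^m$-valued with $\hat\kappa\in C_0^\infty(\R\setminus\{0\})$. By (H$_2$), the Gram matrix of the vectors $G_k(s)$ has an inverse in $H^1_{\rm loc}(0,\infty)$. Hence there is $F\in\DD$, with $F(s)$ in the span of these vectors, such that $\hat\kappa_F=\hat\kappa$ on $\R_+$. Both functions $\kappa_F$ and $\kappa$ are real, so they coincide. A bounded function annihilating all such $\kappa$ has Fourier transform supported at the origin, and is therefore constant. The Hahn--Banach theorem gives the density.
\end{proof}

Let $Q_k(t)=\tau_t(Q_k)$. For $F\in\DD$, relations~\eqref{1.2}, \eqref{1.3}, and~\eqref{1.6} give
\begin{equation}\label{1.8}
W^t(F):=\tau_t(W(F_{-t}))=\Gamma_F(t)W(F),
\end{equation}
where the unitary $\Gamma_F(t)=S(t,0)^*S^{\kappa_F}(t,0)$ solves
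$$
\dot\Gamma_F=i\kappa_F(t)\cdot Q(t)\,\Gamma_F,\qquad\Gamma_F(0)=1 .
$$
As $\kappa_F\in L^1$, the limits $W^\pm(F)=\Gamma_F(\pm\infty)W(F)\in\MM$ exist in norm. They satisfy the Weyl relations, and $\tau_t(W^\pm(F))=W^\pm(F_t)$. Since $F_t\to0$ weakly, $W(F_t)$ tends weakly to $e^{-\|F\|^2/4}$. Therefore $\omega(W^\pm(F))=\lag\vac,W(F)\vac\rag$, and
$$
\WW_\pm W(F)\vac=W^\pm(F)\Omega,\qquad F\in\DD,
$$
defines isometries $\WW_\pm:\FF\to\HH$ such that
\begin{equation}\label{1.9}
e^{itL}\WW_\pm=\WW_\pm e^{it\LR},\qquad W^\pm(F)\WW_\pm=\WW_\pm W(F).
\end{equation}
We also need a standard property of the free field.

\begin{lemma}\label{L:1.2}
For $X,Y\in\MR$, we have $[\sigma_t(X),Y]\to0$ strongly as $|t|\to\infty$.
\end{lemma}
\begin{proof}
Let $\|X\|,\|Y\|\le1$. As $\vac$ is cyclic for $\MR'$, it is enough to apply the commutator to $\vac$. Given $\e>0$, take $Z_1,Z_2\in\MR'$ with $\|(X-Z_1)\vac\|\le\e$ and $\|(Y-Z_2)\vac\|\le\e$. By Kaplansky's theorem, for any $\delta>0$ there are linear combinations $X_1,Y_1$ of Weyl operators in the unit ball of $\MR$ with $\|(X-X_1)\vac\|\le\delta$ and $\|(Y-Y_1)\vac\|\le\delta$. Then, for all $t$,
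$$
\big\|\big([\sigma_t(X),Y]-[\sigma_t(X_1),Y_1]\big)\vac\big\|\le4\e+(2+\|Z_1\|+\|Z_2\|)\delta .
$$
The second commutator tends to zero by~\eqref{1.7}.
\end{proof}

\subsection{Main theorem and its proof}\label{S:1.2}

\begin{theorem}\label{T:1.3}
Let $\beta\in(0,\infty)$, and let {\rm(H$_1$)--(H$_4$)} hold. Then $\WW_\pm$ are unitary, $\WW_\pm^*\MM\WW_\pm=\MR$, and $\WW_\pm^*L\WW_\pm=\LR$. Moreover, properties {\rm(i)--(iii)} of Theorem~B hold.
\end{theorem}

The proof uses two copies of the system, one in $\MM$ and one in $\MM'$. They are coupled to the field at times $r$ and $r'$, respectively, and driven by the same control. For $t\ge\max\{r,r'\}$ and $A,B\in\aA$, put
\begin{align}
\Psi^\kappa_{r,r'}(t)&=S^\kappa(t,r)\,JS^\kappa(t,r')J\,\Xi,\label{1.10}\\
\Phi^\kappa_{r,r'}(t)&=\big\lag\Psi^\kappa_{r,r'}(t),\sigma_t(AJBJ)\Psi^\kappa_{r,r'}(t)\big\rag .\label{1.11}
\end{align}

\begin{proof}[Proof of Theorem~\ref{T:1.3}]
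Fix $A,B\in\aA$ and $\e>0$. By Theorem~\ref{T:3.1}, there is $\kappa\in L_0^1$ such that
$$
\limsup_{t\to+\infty}\ \limsup_{r,r'\to-\infty}\big|\Phi^\kappa_{r,r'}(t)-\lag A^*\Omega,JB\Omega\rag\big|\le\e .
$$
By Lemma~\ref{L:1.1} and~\eqref{1.4}, the same inequality, with $2\e$ in place of $\e$, holds for some control $\kappa_F$ with $F\in\DD$. For every such control, Proposition~\ref{P:2.3} gives
$$
\lim_{t\to+\infty}\ \lim_{r\to-\infty}\ \lim_{r'\to-\infty}\Phi^{\kappa_F}_{r,r'}(t)=\lag A^*\Omega,\WW_-\JR\WW_-^*B\Omega\rag .
$$
Since $\e$ is arbitrary and $\aA\Omega$ is dense in $\HH$, it follows that
$$
\WW_-\JR\WW_-^*=J .
$$
The operator $J$ is onto, so $\WW_-$ is unitary. By Lemma~\ref{L:2.2}, $\WW_-^*\MM\WW_-\subset\MR$. The opposite inclusion and the equality $\WW_-^*L\WW_-=\LR$ follow from~\eqref{1.9}.

The complex conjugate data $\bar H_{\rm S},\bar Q_k,\bar G_k$ also satisfy (H$_1$)--(H$_4$). Complex conjugation on $\HH$ preserves $\MM$ and turns the dynamics into the time-reversed dynamics of the conjugate model. It thus turns $\WW_+$ into the incoming wave operator of that model, which proves the assertions for $\WW_+$.

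Property (i) is now immediate. Property (ii) holds for $\LR$, which on the $l$-particle space is multiplication by $s_1+\dots+s_l$. Property (iii) follows from Lemma~\ref{L:1.2}.
\end{proof}

\section{Mixing and the two-copy formula}\label{S:2}

\subsection{Return to equilibrium}\label{S:2.1}

We need mixing for all constant controls. The results quoted in the Introduction require a small parameter, so we give a direct proof. It does not use (H$_4$).

\begin{proposition}\label{P:2.1}
For all $v\in\R^m$ and $A\in\MM$, we have
$$
e^{itL_v}\to|\Omega_v\rag\lag\Omega_v|,\qquad \tau^v_t(A)\to\omega_v(A)
$$
in the weak operator topology as $|t|\to\infty$.
\end{proposition}
\begin{proof}
The hypotheses are unchanged when $\HS$ is replaced by $\HS-v\cdot Q$, so we take $v=0$. The second limit follows from the first, because $\tau_t(A)Z\Omega=Ze^{itL}A\Omega$ for $Z\in\MM'$. Consider the $\tau$-invariant von Neumann algebras
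$$
\NN_\pm=\MM\cap\{W^\pm(F):F\in\DD\}',\qquad \NN=\NN_+\cap\NN_- .
$$

{\it Step 1.~Reduction to $\NN=\C$.} By~\eqref{1.8},
$$
\|W^+(F_{-t})-W(F_{-t})\|\le C\int_t^\infty|\kappa_F(\rho)|\,\dd\rho,
$$
and similarly for $W^-$. Together with~\eqref{1.7}, this gives
\begin{equation}\label{2.1}
\|[W^\pm(F),\tau_t(A)]\|=\|[W^\pm(F_{-t}),A]\|\to0\quad\text{as }t\to\pm\infty,\qquad A\in\aA .
\end{equation}
So all weak limit points of $\tau_t(A)$ as $t\to\pm\infty$ lie in $\NN_\pm$. Let $P_\pm$ be the projection onto $\overline{\NN_\pm\Omega}$. If $P_\pm\psi=0$, then $\lag\psi,e^{itL}A\Omega\rag\to0$ for all $A\in\aA$. That is, $e^{-itL}\psi\to0$ weakly as $t\to\pm\infty$.

Weak convergence of $e^{itL}\psi$ to zero, in either direction of time, is equivalent to $\lag\psi,e^{itL}\psi\rag\to0$. This condition is even in $t$. The vectors satisfying it thus form a closed subspace containing both $\ker P_+$ and $\ker P_-$. It remains to show that the range of $P_+\wedge P_-$ is $\C\Omega$.

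Let $E_\pm$ be the conditional expectations onto $\NN_\pm$ given by (P$_3$). For $A\in\MM$,
$$
(E_+E_-)^l(A)\Omega=(P_+P_-)^lA\Omega\to(P_+\wedge P_-)A\Omega\quad\text{as }l\to\infty .
$$
If $X$ is a weak limit point of $(E_+E_-)^l(A)$, then $X\Omega=(P_+\wedge P_-)A\Omega$. Hence $E_\pm(X)\Omega=X\Omega$, and $X\in\NN$. So it suffices to prove that $\NN=\C$.

\smallskip
{\it Step 2.~Elements commuting with the couplings.} Let $\CC$ be the algebra of those $X\in\NN$ that commute with all $Q_k(t)$. We claim that $\CC=\C$.

An element of $\CC$ commutes with $W(F)=\Gamma_F(-\infty)^*W^-(F)$ for all $F\in\DD$. Since $\MR$ is a factor, $\CC\subset B(K)$. The algebra $\CC$ is $\tau$-invariant and commutes with the $Q_k$. By~\eqref{1.2}, the generator of $\tau$ on $\CC$ is therefore $i[\HS,\cdot\,]$. Derivations of a finite-dimensional $C^*$-algebra are inner, so there is $h\in\CC$ such that $\HS-h$ commutes with $\CC$. Then $h$ commutes with $\HS$ and with all $Q_k$, and it is scalar by (H$_3$). Thus $\CC$ commutes with $\HS$, and (H$_3$) proves the claim.

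\smallskip
{\it Step 3.~Comparison of incoming and outgoing fields.} An element $X\in\NN$ commutes with
$$
W^+(\vartheta F)W^-(\vartheta F)^*=\Gamma_{\vartheta F}(+\infty)\Gamma_{\vartheta F}(-\infty)^*,\qquad\vartheta\in\R,\ F\in\DD .
$$
This expression is norm-analytic in $\vartheta$. Differentiating at $\vartheta=0$, we get
$$
\int_\R\kappa_F(t)\cdot[X,Q(t)]\,\dd t=0 .
$$
By Lemma~\ref{L:1.1}, the bounded weakly continuous functions $[X,Q_k(t)]$ are constant in $t$.

By the mean ergodic theorem, the two averages $T^{-1}\int_0^TQ_k(\pm t)\,\dd t$ converge strongly to one Hermitian element $M_k\in\MM$. By~\eqref{2.1}, $M_k\in\NN$. With $\PP=\MM\cap\NN'$, we have shown that
\begin{equation}\label{2.2}
Q_k(t)-M_k\in\PP,\qquad t\in\R .
\end{equation}

{\it Step 4.~The means are scalar.} By~\eqref{2.2}, $\Gamma_F(t)$ is the product of a unitary in $\PP$ and the solution $\tilde\Gamma_F(t)\in\NN$ of $\partial_t\tilde\Gamma_F=i\kappa_F\cdot M\,\tilde\Gamma_F$, $\tilde\Gamma_F(0)=1$. Also $W^-(F)\in\PP$. Hence
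$$
W(F)XW(F)^*=\tilde\Gamma_F(-\infty)^*X\tilde\Gamma_F(-\infty),\qquad X\in\NN .
$$
By the Weyl relations, these automorphisms of $\NN$ commute with each other. Replacing $F$ by $\vartheta F$ and differentiating, we see that the derivations $[b_F\cdot M,\cdot\,]$ of $\NN$ commute, where $b_F=\int_{-\infty}^0\kappa_F\,\dd t$. By Lemma~\ref{L:1.1}, $b_F$ ranges over $\R^m$. So $[M_k,M_l]$ commutes with $\NN$, and in particular with $M_k$. Then
$$
e^{itM_k}M_le^{-itM_k}=M_l+it[M_k,M_l],
$$
and boundedness in $t$ forces $[M_k,M_l]=0$. In view of~\eqref{2.2}, $M_l$ commutes with all $Q_k(t)$. By Step~2, it is scalar. Now~\eqref{2.2} shows that $\NN=\CC=\C$.
\end{proof}

\subsection{The two-copy formula}\label{S:2.2}

For $A\in\MM$, put $\Lambda(A)=\WW_-^*A\WW_-$. By~\eqref{1.9}, $\Lambda\circ\tau_t=\sigma_t\circ\Lambda$.

\begin{lemma}\label{L:2.2}
For $A\in\MM$ and $t\in\R$, we have
$$
S(t,r)^*\sigma_t(A)S(t,r)\to1\otimes\sigma_t(\Lambda(A))\quad\text{weakly as }r\to-\infty .
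$$
In particular, $\Lambda(A)\in\MR$.
\end{lemma}
\begin{proof}
By~\eqref{1.6}, the left-hand side is $\sigma_r\tau_{-r}(\tau_t(A))$, so we may take $t=0$. Let $\xi_1,\xi_2\in K\otimes\bar K\otimes\vac$ and $F_1,F_2\in\DD$. The vectors $\xi_i$ are fixed by $e^{ir\LR}$, and $W(F)=\sigma_r\tau_{-r}(W^r(F))$. Therefore
$$
\lag W(F_1)\xi_1,\sigma_r\tau_{-r}(A)W(F_2)\xi_2\rag=\big\lag\xi_1,\tau_{-r}\big(W^r(F_1)^*AW^r(F_2)\big)\xi_2\big\rag .
$$
By the norm convergence of $W^r(F_i)$ and Proposition~\ref{P:2.1}, this tends to
$$
\lag\xi_1,\xi_2\rag\,\omega\big(W^-(F_1)^*AW^-(F_2)\big)=\lag\xi_1,\xi_2\rag\,\lag W(F_1)\vac,\Lambda(A)W(F_2)\vac\rag .
$$
The vectors $W(F)\xi$ are total in $\HH$, which proves the convergence. The limit lies in $\MM$, so $\Lambda(A)\in\MR$.
\end{proof}

\begin{proposition}\label{P:2.3}
For $A,B\in\aA$ and $F\in\DD$, we have
$$
\lim_{t\to+\infty}\ \lim_{r\to-\infty}\ \lim_{r'\to-\infty}\Phi^{\kappa_F}_{r,r'}(t)=\lag A^*\Omega,\WW_-\JR\WW_-^*B\Omega\rag .
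$$
\end{proposition}
\begin{proof}
Let $A_{t,r}=S^{\kappa_F}(t,r)^*\sigma_t(A)S^{\kappa_F}(t,r)$, and define $B_{t,r}$ in the same way. Since $\MM$ and $J\MM J$ commute,
$$
\Phi^{\kappa_F}_{r,r'}(t)=\lag A_{t,r}^*\Xi,JB_{t,r'}\Xi\rag .
$$
By~\eqref{1.3} and Lemma~\ref{L:2.2}, $A_{t,r}$ converges weakly as $r\to-\infty$ to $1\otimes A_t$, where
$$
A_t=W(F)\,\sigma_t\Big(\Lambda\big(W(F_{-t})^*AW(F_{-t})\big)\Big)W(F)^*\in\MR .
$$
The same holds for $B$. So the two inner limits exist and give $\lag A_t^*\vac,\JR B_t\vac\rag$. By~\eqref{1.7} and Lemma~\ref{L:1.2}, we have, in norm as $t\to+\infty$,
$$
B_t\vac=\sigma_t(\Lambda(B))\vac+o(1)=e^{it\LR}\WW_-^*B\Omega+o(1),
$$
and likewise $A_t^*\vac=e^{it\LR}\WW_-^*A^*\Omega+o(1)$. It remains to note that $\JR$ commutes with $e^{it\LR}$.
\end{proof}

\section{Synchronisation by a finite-dimensional control}\label{S:3}

This section is devoted to the following controllability property.

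\begin{theorem}\label{T:3.1}
For any $A,B\in\aA$ and $\e>0$, there is a piecewise constant, compactly supported control $\kappa\in L^1_0$ such that
$$
\limsup_{t\to+\infty}\ \limsup_{r,r'\to-\infty}\big|\Phi^\kappa_{r,r'}(t)-\lag A^*\Omega,JB\Omega\rag\big|\le\e .
$$
\end{theorem}

\subsection{Retarded solutions}\label{S:3.1}

For $Y\in B(K)$, write $Y^\sharp=JYJ$. Let $r,r'\in[-\infty,0)$, and let $\ell,\ell'$ be the indicator functions of $(r,\infty)$ and $(r',\infty)$. Consider the equation
\begin{equation}\label{3.1}
i\dot\Psi=\big(\ell(t)H^\kappa(t)-\ell'(t)JH^\kappa(t)J\big)\Psi,
\end{equation}
and denote its propagator by $\UU(t,\rho)$. The next definition describes the solutions in which every excitation of the field has been emitted by the two copies.

\begin{definition}\label{D:3.2}
A solution $\Psi:\R\to\HH$ of~\eqref{3.1} with unit norm is \emph{retarded} if, for all $t\in\R$ and all $F\in\zz$ with $\hat F\in L^1$, the vector $\Psi(t)$ lies in the domain of $a(F)$ and
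\begin{multline}\label{3.2}
a(F)\Psi(t)=-\frac i{\sqrt2}\sum_{k=1}^m\int_{-\infty}^t\UU(t,\rho)\Big(\ell(\rho)\lag F,G_{k,\rho}\rag Q_k\\-\ell'(\rho)\lag F,G_{k,\rho}^\sharp\rag Q_k^\sharp\Big)\Psi(\rho)\,\dd\rho .
\end{multline}
\end{definition}

The Fourier transforms of $G_{k,\rho}$ and $G_{k,\rho}^\sharp$ are $\hat G_k(x-\rho)$ and its conjugate. So the scalar products in~\eqref{3.2} have $L^1(\dd\rho)$-norm at most $\|\hat F\|_{L^1}\|\hat G_k\|_{L^1}$. Since $\|a^*(F)\Psi\|^2=\|a(F)\Psi\|^2+\|F\|^2$, every retarded solution satisfies
\begin{equation}\label{3.3}
\|\varphi(F)\Psi(t)\|\le C\big(\|\hat F\|_{L^1}+\|\hat F\|_{L^2}\big),\qquad t\in\R .
\end{equation}
The constant does not depend on $\kappa$, $r$, or $r'$.

\begin{lemma}\label{L:3.3}
The following solutions are retarded.
\begin{enumerate}
\item[\rm(a)] For finite $r,r'$, the solution equal to $\Xi$ for $t\le\min\{r,r'\}$. It coincides with~\eqref{1.10} for $t\ge\max\{r,r'\}$, and we denote it by the same symbol.
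\item[\rm(b)] For $r=r'=-\infty$ and a control equal to a constant $v$ on $(-\infty,0]$, the solution $\Psi_*$ with $\Psi_*(0)=\Omega_v$. It equals $e^{it\LR}\Omega_v$ for $t\le0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), commute $a(F)$ through the Dyson series, using $a(F)\Xi=0$ and $[a(F),\varphi(G)]=\lag F,G\rag/\sqrt2$. This gives~\eqref{3.2}.

For (b), relation~\eqref{1.5} and Proposition~\ref{P:2.1} show that
$$
\Psi^\kappa_{r,r}(0)=e^{irL_v}\Xi\to\lag\Omega_v,\Xi\rag\,\Omega_v\quad\text{weakly as }r\to-\infty .
$$
Hence $\Psi^\kappa_{r,r}(t)\to\lag\Omega_v,\Xi\rag\Psi_*(t)$ weakly for each $t$. The right-hand side of~\eqref{3.2} converges weakly by dominated convergence, and the graph of $a(F)$ is weakly closed. Dividing by $\lag\Omega_v,\Xi\rag>0$, we obtain~\eqref{3.2} for $\Psi_*$.
\end{proof}

\subsection{Applying and removing a large force}\label{S:3.2}

Let $\nu$ be as in (H$_4$), let $\mu$ be the largest eigenvalue of $\nu\cdot Q$, and let $e$ be a corresponding unit eigenvector. Put $p=|e\rag\lag e|$ and $q_k=\lag e,Q_ke\rag$.

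\begin{lemma}\label{L:3.4}
For $u>0$, we have $\omega_{u\nu}(1-p)\le C/u$.
\end{lemma}
\begin{proof}
Put $v=u\nu$. Let $f$ be a unit eigenvector of $\nu\cdot Q$ with eigenvalue $\mu'<\mu$, and let $Y=|e\rag\lag f|$. By Lemma~\ref{L:3.3} and~\eqref{3.3}, $\|\varphi(G_k)\Omega_v\|\le C$ uniformly in $u$. So~\eqref{1.2} shows that $Y\Omega_v$ lies in the domain of $L_v$, and
$$
L_vY\Omega_v=[H^v(0),Y]\Omega_v=-u(\mu-\mu')Y\Omega_v+O(1).
$$
On the other hand, the inequality $-x\le e^{-x}$ and (P$_1$) give
$$
-\beta\lag Y\Omega_v,L_vY\Omega_v\rag\le\|e^{-\beta L_v/2}Y\Omega_v\|^2=\|Y^*\Omega_v\|^2\le1 .
$$
Thus $\omega_v(|f\rag\lag f|)=\|Y\Omega_v\|^2\le C/u$. We sum over an eigenbasis of $e^\bot$.
\end{proof}

At time $t$, the system interacts mainly with the modes whose Fourier variable $x$ is close to $t$. The tails are controlled by
$$
\theta(y)=\sum_{k=1}^m\Big(\|\hat G_k\|_{L^1(|x|\ge y)}+\|\hat G_k\|_{L^2(|x|\ge y)}\Big)\le C(1+y)^{\frac12-\alpha},\qquad y\ge0,
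$$
which is integrable by (H$_1$). For $R>0$, let $\Pi$ be the orthogonal projection of $\zz$ onto the functions whose Fourier transform is supported in $[-R,\infty)$. Then
$$
\HH=\HH_1\otimes\HH_2,\qquad\HH_1=K\otimes\bar K\otimes\Gamma(\Pi\zz),\qquad\HH_2=\Gamma((1-\Pi)\zz).
$$
The second factor describes the radiation that has already left at time zero. For $\rho\le-R$, the norms of $\Pi G_{k,\rho}$ and $\Pi G^\sharp_{k,\rho}$ are at most $\theta(|\rho|-R)$. So these functions of $\rho$ belong to $L^1(\R_-;\zz)$, and we can define
$$
c=-\frac i{\sqrt2}\sum_{k=1}^mq_k\int_{-\infty}^0\Pi\big(G_{k,\rho}-G^\sharp_{k,\rho}\big)\,\dd\rho\in\Pi\zz .
$$
Let $\zeta_c\in\Gamma(\Pi\zz)$ be the unit coherent vector with $a(F)\zeta_c=\lag F,c\rag\zeta_c$. Put
$$
\zeta=e\otimes\bar e\otimes\zeta_c\in\HH_1,\qquad P=|\zeta\rag\lag\zeta|\otimes1_{\HH_2}.
$$
The vector $\zeta$ depends on $R$, but not on the control. The next lemma says that pinning both copies near $e$ also fixes the state of the field in $\HH_1$.

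\begin{lemma}\label{L:3.5}
For any $R,\e>0$, there are $T_0,\delta>0$ with the following property. Let $\Psi$ be a retarded solution with $r,r'\le-T_0$ and $\kappa=u\nu$ on $[-T_0,0]$, where $u\ge1/\delta$. If
\begin{equation}\label{3.4}
\int_{-T_0}^0\Big(\|(1-p)\Psi(\rho)\|+\|(1-p^\sharp)\Psi(\rho)\|\Big)\dd\rho\le\delta,
\end{equation}
then $\|(1-P)\Psi(0)\|\le\e$.
\end{lemma}
\begin{proof}
Let $T_0\ge1$; its value is fixed in Step~2.

{\it Step 1.~Time averages.} For $Y\in B(K)$ and an interval $I\subset[-T_0,0]$, apply~\eqref{1.2} with $\VV=\UU$. The matrix $Y$ commutes with $JH^\kappa J$, and $\|[H(\rho),Y]\Psi(\rho)\|\le C\|Y\|$ by~\eqref{3.3}. Hence
\begin{equation}\label{3.5}
\Big\|\int_I\UU(0,\rho)[\nu\cdot Q,Y]\Psi(\rho)\,\dd\rho\Big\|\le\frac{CT_0\|Y\|}u .
\end{equation}
Put
$$
y_k(\rho)=\UU(0,\rho)\big(\ell(\rho)Q_k-q_k\big)\Psi(\rho),\qquad y'_k(\rho)=\UU(0,\rho)\big(\ell'(\rho)Q^\sharp_k-q_k\big)\Psi(\rho).
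$$
These functions are bounded by $C$ on $\R_-$. With $Y_k=(\nu\cdot Q-\mu)^{-1}(1-p)Q_kp$, where the inverse is taken on $e^\bot$, we have
$$
Q_k-q_k=[\nu\cdot Q,Y_k]+(Q_k-q_k)(1-p).
$$
So~\eqref{3.4}, \eqref{3.5}, and the same argument for the second copy give
\begin{equation}\label{3.6}
\Big\|\int_Iy_k\,\dd\rho\Big\|+\Big\|\int_Iy'_k\,\dd\rho\Big\|\le CT_0\delta .
\end{equation}

{\it Step 2.~The field.} Let $\{F^{(l)}\}$ be an orthonormal basis of $\Pi\zz$ whose elements have integrable Fourier transforms. Since $\UU(0,\rho)\Psi(\rho)=\Psi(0)$, formula~\eqref{3.2} shows that the vectors $\big(a(F^{(l)})-\lag F^{(l)},c\rag\big)\Psi(0)$ are the components, in this basis, of
$$
Z=-\frac i{\sqrt2}\sum_{k=1}^m\int_{-\infty}^0\Big(\Pi G_{k,\rho}\otimes y_k(\rho)-\Pi G^\sharp_{k,\rho}\otimes y'_k(\rho)\Big)\dd\rho\in\Pi\zz\otimes\HH .
$$
Thus $\|Z\|^2$ is the expectation in $\Psi(0)$ of the number operator of $\Gamma(\Pi\zz)$ displaced by $c$. That operator dominates $1-P_c$, where $P_c=|\zeta_c\rag\lag\zeta_c|$. Hence $\|(1-P_c)\Psi(0)\|\le\|Z\|$.

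Approximate the functions $\Pi G_{k,\rho}$ and $\Pi G^\sharp_{k,\rho}$ in $L^1(\R_-;\zz)$ by compactly supported step functions, so closely that $Z$ changes by at most $\e/4$. As $y_k$ and $y_k'$ are bounded by $C$, this choice depends only on $R$ and $\e$. Choose $T_0\ge1$ so that the step functions are supported in $[-T_0,0]$. By~\eqref{3.6},
$$
\|(1-P_c)\Psi(0)\|\le\e/4+C_{R,\e}\,\delta .
$$

{\it Step 3.~The small system.} The projection $p$ commutes with $\nu\cdot Q$. By~\eqref{1.2} and~\eqref{3.3}, the function $\|(1-p)\Psi(\rho)\|$ is therefore Lipschitz on $[-T_0,0]$, with a constant independent of $u$. So~\eqref{3.4} implies $\|(1-p)\Psi(0)\|\le C\sqrt\delta$ for $\delta\le1$, and the same holds for $p^\sharp$. Since $P$ is the product of the commuting projections $p$, $p^\sharp$, and $P_c$, the lemma follows for small $\delta$.
\end{proof}

The force can be removed with almost no radiation, and with a prescribed integral.

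\begin{lemma}\label{L:3.6}
For any $v,b\in\R^m$ and $\e>0$, there is $T>0$ and a piecewise constant control $\kappa$ on $\R_+$, vanishing for $t>T$, such that $\int_0^T\kappa\,\dd t=b$ and
$$
\|\UU(t,0)\Omega_v-e^{it\LR}\Omega\|\le\e,\qquad t\ge T .
$$
\end{lemma}
\begin{proof}
Let $v_l=(1-l/N)v$ for $0\le l\le N$, and let
$$
U=e^{-it_{N-1}L_{v_{N-1}}}\cdots e^{-it_1L_{v_1}} .
$$
Send $t_1,\dots,t_{N-1}$ to $+\infty$ one after another. By Proposition~\ref{P:2.1}, the iterated limit of $\lag\Omega,U\Omega_v\rag$ is
$$
\prod_{l=1}^N\lag\Omega_{v_l},\Omega_{v_{l-1}}\rag=\prod_{l=1}^N\Big(1-\tfrac12\|\Omega_{v_l}-\Omega_{v_{l-1}}\|^2\Big).
$$
Here we used that scalar products in the natural cone are real. By (P$_2$), each factor is at least $1-C_vN^{-2}$, so the product tends to $1$ as $N\to\infty$. We fix $N$ and positive times $t_l$ such that $\|U\Omega_v-\Omega\|\le\e/2$.

To adjust the integral, we append an interval of length $t'$ on which the control equals $w=(b-\sum_{l=1}^{N-1}t_lv_l)/t'$. For large $t'$, we have
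$$
\|e^{-it'L_w}\Omega-\Omega\|\le2\|\Omega-\Omega_w\|\le\e/2 .
$$
Let $T=t'+\sum_lt_l$. By~\eqref{1.5}, $\UU(t,0)=e^{it\LR}e^{-i(t-T)L}e^{-it'L_w}U$ for $t\ge T$. Since $L\Omega=0$, the required estimate follows.
\end{proof}

\subsection{Proof of Theorem~\ref{T:3.1}}\label{S:3.3}

Let $\e\in(0,1)$. We prove the estimate with $C\e$ on the right-hand side, where $C$ may now depend on $A$ and $B$, but not on $\e$.

\smallskip
{\it Step 1.~Choice of the control.} Fix $R$ such that $\int_R^\infty\theta\,\dd y\le\e$, and take $T_0,\delta$ from Lemma~\ref{L:3.5}. By Lemma~\ref{L:3.4}, there is $u\ge1/\delta$ such that $v=u\nu$ satisfies
\begin{equation}\label{3.7}
2T_0\,\omega_v(1-p)^{1/2}<\delta .
\end{equation}
By Proposition~\ref{P:2.1}, $\omega(\tau_t^v(1-p))\to\omega_v(1-p)$ as $t\to\infty$. So there is $T_1>T_0$ with
\begin{equation}\label{3.8}
2\int_{-T_0}^0\omega\big(\tau^v_{\rho+T_1}(1-p)\big)^{1/2}\dd\rho<\delta .
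\end{equation}
Let $\kappa=0$ for $t<-T_1$ and $\kappa=v$ on $[-T_1,0]$. On $\R_+$, let $\kappa$ be the control of Lemma~\ref{L:3.6} with $b=-T_1v$. Then $\kappa\in L^1_0$.

We compare $\Psi^\kappa_{r,r'}$ with the solution $\Psi_*$ of Lemma~\ref{L:3.3}(b) for the control equal to $v$ on $\R_-$ and to $\kappa$ on $\R_+$. Both are retarded, and they solve the same equation for $t\ge0$. By Lemma~\ref{L:3.6},
\begin{equation}\label{3.9}
\big|\lag\Psi_*(t),\sigma_t(AJBJ)\Psi_*(t)\rag-\lag A^*\Omega,JB\Omega\rag\big|\le C\e,\qquad t\ge T .
\end{equation}

{\it Step 2.~The state at time zero.} By~\eqref{3.7} and the equality $J\Omega_v=\Omega_v$, the solution $\Psi_*$ satisfies~\eqref{3.4}. Now let $r,r'<-T_1$ and $\rho\in[-T_0,0]$. The propagator of the second copy commutes with $\MM$. So, using~\eqref{1.6} twice, we get
$$
\|(1-p)\Psi^\kappa_{r,r'}(\rho)\|^2=\big\lag\Xi,\tau_{-T_1-r}\big(\tau^v_{\rho+T_1}(1-p)\big)\Xi\big\rag .
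$$
This does not depend on $r'$, and it tends to $\omega(\tau^v_{\rho+T_1}(1-p))$ as $r\to-\infty$. The same formula, with $r'$ in place of $r$, holds for $p^\sharp$. By~\eqref{3.8} and dominated convergence, there is $r_0<-T_1$ such that $\Psi^\kappa_{r,r'}$ satisfies~\eqref{3.4} for all $r,r'\le r_0$.

From now on, $\Psi$ denotes either $\Psi_*$ or $\Psi^\kappa_{r,r'}$ with $r,r'\le r_0$. By Lemma~\ref{L:3.5}, there is a unit vector $\eta\in\HH_2$, depending on $\Psi$, such that
\begin{equation}\label{3.10}
\|\Psi(0)-\zeta\otimes\eta\|\le2\e .
\end{equation}

{\it Step 3.~The departed radiation has little influence.} For $t\ge0$, let $\VV(t,0)$ be the propagator of the equation obtained from~\eqref{3.1} by replacing $G_{k,t}$ and $G^\sharp_{k,t}$ with $\Pi G_{k,t}$ and $\Pi G^\sharp_{k,t}$. It acts only on $\HH_1$, and it is the same for all the solutions $\Psi$ under consideration. The Fourier transforms of $(1-\Pi)G_{k,t}$ and $(1-\Pi)G^\sharp_{k,t}$ have $L^1$- and $L^2$-norms at most $\theta(R+t)$. Thus~\eqref{1.2} with $Y=1$ and~\eqref{3.3} give
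$$
\|\Psi(t)-\VV(t,0)\Psi(0)\|\le C\int_0^\infty\theta(R+\rho)\,\dd\rho\le C\e,\qquad t\ge0 .
$$
Together with~\eqref{3.10}, this shows that, for every bounded operator $X$ on $\HH_1$ and every $t\ge0$,
\begin{equation}\label{3.11}
\big|\lag\Psi(t),X\Psi(t)\rag-\lag\VV(t,0)\zeta,X\VV(t,0)\zeta\rag\big|\le C\e\|X\| .
\end{equation}
The second term does not depend on $\Psi$.

\smallskip
{\it Step 4.~Conclusion.} The operator $AJBJ$ is a finite sum $\sum_iY_iW(F^{(i)})$, where the $Y_i$ are matrices on $K\otimes\bar K$ and the $F^{(i)}\in\zz$ have integrable Fourier transforms. The operators
$$
X_t=\sum_iY_i\,W\big(\Pi F^{(i)}_t\big)
$$
act on $\HH_1$ and satisfy $\|X_t\|\le C$. We have $W(F)=W(\Pi F)W((1-\Pi)F)$ and $\|(W(F)-1)\psi\|\le\|\varphi(F)\psi\|$. So~\eqref{3.3} yields
$$
\big\|\big(\sigma_t(AJBJ)-X_t\big)\Psi(t)\big\|\le C\sum_i\Big(\|\hat F^{(i)}\|_{L^1(x<-R-t)}+\|\hat F^{(i)}\|_{L^2(x<-R-t)}\Big).
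$$
The right-hand side does not depend on $\Psi$ and tends to zero as $t\to+\infty$. Applying~\eqref{3.11} with $X=X_t$ to both $\Psi^\kappa_{r,r'}$ and $\Psi_*$, we obtain
$$
\limsup_{t\to+\infty}\ \sup_{r,r'\le r_0}\big|\Phi^\kappa_{r,r'}(t)-\lag\Psi_*(t),\sigma_t(AJBJ)\Psi_*(t)\rag\big|\le C\e .
$$
This inequality and~\eqref{3.9} prove the theorem.\qed

\section{Examples}\label{S:4}

\subsection{The spin--boson model}\label{S:4.1}

\begin{proof}[Proof of Theorems~A and~B]
Polar coordinates identify $L^2(\R^3)$ with $L^2(\R_+;\GG)$, where $\GG=L^2(S^2)$. The form factor $\lambda g$ becomes $\lambda s^{a+1}\chi(s)\mathbf 1$, where $\mathbf 1$ is the constant function on the sphere. The function
$$
b(s)=\Big(\frac s{1-e^{-\beta s}}\Big)^{1/2}
$$
is smooth and positive on $\R$, and its derivatives grow at most polynomially. The thermal form factor is
$$
G(s)=\lambda|s|^{a+\frac12}b(s)\chi(s)\mathbf 1,\qquad s\in\R .
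$$
For $a=-1/2$, this is a Schwartz function. For $a>1/2$, it belongs to $H^\alpha$ for all $\alpha<a+1$. For $a=1/2$, we first multiply the elements of $\zz$ by $i\mathop{\rm sgn}s$. This unitary map preserves $\rr$ and commutes with $e^{its}$ and with $F\mapsto F^\sharp$. Its second quantisation therefore takes the model and its wave operators to those with the Schwartz form factor $i\lambda s\,b(s)\chi(s)\mathbf 1$. Thus (H$_1$) holds in all cases.

Condition (H$_2$) holds because $\lambda\chi$ has no zeros. Two non-commuting Hermitian $2\times2$ matrices have no common eigenvector, which gives (H$_3$). Finally, $Q$ is not scalar, which gives (H$_4$). Theorem~\ref{T:1.3} applies.
\end{proof}

\subsection{Systems with more levels}\label{S:4.2}

Consider an $n$-level atom coupled to the electromagnetic field in the dipole approximation. Here $m=3$, the $Q_k$ are the components of the dipole moment, and $\GG$ is the space of square-integrable tangent vector fields on $S^2$. The form factors are
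$$
g_k(s)=i\lambda s^{3/2}\chi(s)\,\epsilon_k,\qquad\lambda\ne0,
$$
where $\epsilon_k$ is the tangential part of the $k$th coordinate vector and $\chi$ is as in~\eqref{0.2}. The functions $G_k(s)=i\lambda s\,b(s)\chi(s)\epsilon_k$ are Schwartz, and the $\epsilon_k$ are orthogonal in $\GG$. So (H$_1$) and (H$_2$) hold. Conditions (H$_3$) and (H$_4$) hold for an open dense set of matrices $(\HS,Q_1,Q_2,Q_3)$. They also hold for every $\HS$ when the $Q_k$ are the spin matrices of an irreducible representation of $SU(2)$.

We end with the scope of the hypotheses. Condition (H$_3$) is necessary: a non-scalar matrix $Y$ commuting with $\HS$ and all $Q_k$ gives a second vector $Y\Omega$ in $\ker L$, whereas $\ker\LR$ is one-dimensional. For $n=2$, (H$_4$) follows from (H$_3$), so under (H$_1$) and (H$_2$) completeness is equivalent to (H$_3$). We do not know whether (H$_4$) can be dropped for general $n$. The proof does not cover form factors with compact support, nor the exponents $a<1/2$ other than $a=-1/2$.

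\end{document}
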